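\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\Ma}{\mathrm{Ma}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sq}{\mathsf q}
\newcommand{\sS}{\mathsf s}

\begin{document}

\title[Polyatomic BGK model far from Maxwellians]{Ellipsoidal BGK model for polyatomic molecules far from Maxwellians: The sonic limit of evaporation and the splitting of shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady plane flows of large amplitude for the ellipsoidal BGK model of a polyatomic gas whose relaxation parameter $\theta>0$ is small. For molecules with at least two internal degrees of freedom, we prove that steady evaporation into a half-space is possible at Mach number $\mu>0$ if and only if $\mu\le1$. We also find the limit as $\theta\to0$ of every shock profile. Up to an explicit critical Mach number the shock is fully dispersed. Above it, the shock splits into a monatomic kinetic shock and a relaxation zone of width $1/\theta$. Both results come from the jump of the dissipation at $\theta=0$, and rest on pointwise estimates that are uniform in $\theta$.
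\end{abstract}
\maketitle

\section{Introduction}

In computations of rarefied flows, the collision integral of the Boltzmann equation is often replaced by the relaxation operator of Bhatnagar, Gross and Krook \cite{BGK}. For molecules with internal structure a standard choice is the ellipsoidal model of Andries, Le Tallec, Perlat and Perthame \cite{ALPP}. This paper concerns its steady plane solutions:
\begin{equation}\label{eq}
v_1\partial_xF=\M_{\nu,\theta}(F)-F .
\end{equation}
Here $F=F(x,v,I)$ with $v\in\R^3$ and $I\ge0$. A molecule has $\delta>0$ internal degrees of freedom, internal energy $E_I=I^{2/\delta}$ and total energy $E=\frac12|v|^2+E_I$. The collision frequency, a positive continuous function of the density and temperature, has been absorbed into $x$. Thus $x$ is the optical length, and our results hold for every such frequency.

We consider solutions that are axially symmetric in $(v_2,v_3)$. Put $\av{F}=\int F\,dv\,dI$, $n=3+\delta$ and $\gamma=(n+2)/n$. The macroscopic fields are
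\begin{gather*}
\rho=\av F,\quad \rho u=\av{v_1F},\quad \rho T_1=\av{(v_1-u)^2F},\quad \rho T_2=\av{v_2^2F},\quad \rho T_3=\tfrac2\delta\av{E_IF},\\
T_{tr}=\tfrac13(T_1+2T_2),\qquad T=\tfrac1n(3T_{tr}+\delta T_3).
\end{gather*}
With $\Lambda_\delta^{-1}=\int_0^\infty e^{-E_I}dI$, define the Gaussians
\[
G[\rho,u,t_1,t_2,t_3]=\frac{\rho\Lambda_\delta}{(2\pi)^{3/2}t_1^{1/2}t_2\,t_3^{\delta/2}}
\exp\Big(-\frac{(v_1-u)^2}{2t_1}-\frac{v_2^2+v_3^2}{2t_2}-\frac{E_I}{t_3}\Big).
\]
For $-1/2<\nu<1$ and $0\le\theta\le1$, the model is $\M=\M_{\nu,\theta}(F)=G[\rho,u,\T_1,\T_2,\T_3]$, where
\[
\T_i=\theta T+(1-\theta)\{(1-\nu)T_{tr}+\nu T_i\}\quad(i=1,2),\qquad \T_3=\theta T+(1-\theta)T_3 .
\]
We call a Gaussian a \emph{two-temperature Maxwellian} if $t_1=t_2$, and a \emph{Maxwellian} if $t_1=t_2=t_3$. The Mach number of a Maxwellian is $\Ma=u/\sqrt{\gamma T}$.

It takes about $1/\theta$ collisions to exchange internal and translational energy. Small $\theta$ is used to model gases with large bulk viscosity, such as carbon dioxide \cite{KA}. Yun \cite{Yun} proved global existence for the time-dependent model near a Maxwellian. He also found a dichotomy: the kernel of the linearized operator gains a dimension at $\theta=0$, where the internal energy is conserved separately. The gas therefore has two speeds of sound, the equilibrium speed $\sqrt{\gamma T}$ and the larger frozen speed $\sqrt{5T_{tr}/3}$.

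We use this dichotomy to answer two classical questions about flows far from equilibrium. The first is whether a gas can evaporate steadily at supersonic speed. Numerical evidence says that it cannot \cite{BGS,Fr}, but the known entropy inequalities are not sharp at Mach number one. The second is whether the two-scale picture of shocks in relaxing gases \cite{BT,ZR} follows from a kinetic equation.

\subsection{Main results}
Let $J$ be $[0,L]$, $[0,\infty)$ or $\R$. A \emph{steady flow} on $J$ is an axially symmetric $F\ge0$ with the following properties.
\begin{itemize}
\item Its fields are continuous, and $\rho,T_1,T_2,T_3>0$.
\item It solves \eqref{eq} in mild form, with Maxwellian inflow $M_l$ at $0$ and $M_r$ at $L$:
\begin{equation}\label{mild}
F(x)=e^{-x/v_1}M_l1_{v_1>0}+e^{(L-x)/v_1}M_r1_{v_1<0}+\int_JK(x-y,v_1)\M(y)\,dy,
\end{equation}
where $K(z,w)=|w|^{-1}e^{-z/w}1_{zw>0}$. The inflow term of an infinite end is omitted.
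\item At an infinite end its fields converge to those of a Maxwellian (a two-temperature Maxwellian if $\theta=0$). By \eqref{mild}, $F$ then converges to this \emph{far field}.
\end{itemize}
The inflows and far fields are the \emph{end data}. An \emph{evaporation layer} is a steady flow on $[0,\infty)$ whose inflow is at rest and whose far field has $u>0$.

\begin{theorem}\label{evap}
Let $-1/2<\nu<1$ and $\delta\ge2$. There is $\theta_0=\theta_0(\nu,\delta)>0$ such that the following holds for $0<\theta\le\theta_0$, every inflow Maxwellian at rest, and every $\mu>0$. An evaporation layer with far-field Mach number $\mu$ exists if and only if $\mu\le1$.
\end{theorem}

The condition $\delta\ge2$ holds for every molecule that rotates. The reason behind the theorem is as follows. For small $\theta$ a layer consists of a thin frozen Knudsen layer followed by a long relaxation zone. The gas leaves the first with its internal modes still at the wall temperature, and a frozen-supersonic stream could not absorb this heat. That leaves enough room for a non-sharp entropy inequality to show that the stream is slower than frozen sound. In the relaxation zone the flow follows a scalar differential equation, which does not let it cross the equilibrium speed of sound.

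To state the second result, we introduce the conserved fluxes
\[
j=\av{v_1F},\qquad P=\av{v_1^2F},\qquad Q=\av{v_1EF}.
\]
For $j,Q>0$ put $\omega=P/j$ and $u_*=5\omega/8$. The two-temperature Maxwellians with these fluxes are
\begin{equation}\label{ray}
N_u=G[j/u,u,t_{tr},t_{tr},t_I],\qquad t_{tr}=u(\omega-u),\qquad \delta t_I=2Q/j-5\omega u+4u^2 .
\end{equation}
We call $u$ \emph{admissible} if $t_{tr},t_I>0$. The state $N_u$ is faster than frozen sound exactly when $u>u_*$. It is a Maxwellian exactly when $u$ is one of the roots $u_+\le u_-$ of
\begin{equation}\label{roots}
\delta(t_I-t_{tr})=(n+1)u^2-(n+2)\omega u+2Q/j=(n+1)(u-u_+)(u-u_-).
\end{equation}
If the roots are distinct, $u_+$ is subsonic and $u_-$ is supersonic. The relaxation equation is
\begin{equation}\label{ode}
U(U-u_*)\,U'=-k_\delta(U-u_+)(U-u_-),\qquad k_\delta=\frac{3(n+1)}{8n}.
\end{equation}
Given a Maxwellian $M_-=N_{u_-}$ with $\Ma>1$, a \emph{shock profile} is a steady flow on $\R$ that tends to $M_-$ at $-\infty$ and to $M_+=N_{u_+}$ at $+\infty$. We have $u_-=u_*$ when the Mach number of $M_-$ equals
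\[
\Ma_c=\sqrt{\frac{5(3+\delta)}{3(5+\delta)}} .
\]

\begin{theorem}\label{shock}
Let $-1/2<\nu<1$ and $\delta>0$, and let $M_-$ have Mach number $\Ma>1$. A shock profile exists for every $0<\theta\le1$. Any family $F^\theta$ of such profiles can be translated so that
\[
\|F^\theta(y/\theta)-N_{U(y)}\|_{L^1_{v,I}}\to0\qquad(\theta\to0),
\]
where $U$ is as follows.
\begin{enumerate}
\item If $\Ma<\Ma_c$, then $U$ is the smooth solution of \eqref{ode} that decreases from $u_-$ to $u_+$. If $\Ma=\Ma_c$, then $U=u_-$ on a half-line, has a corner at its end, and then decreases to $u_+$ according to \eqref{ode}. In both cases the convergence is uniform on $\R$.
\item If $\Ma>\Ma_c$, then $U=u_-$ for $y<0$. For $y>0$ it solves \eqref{ode} with $U(0+)=2u_*-u_-$ and decreases to $u_+$. The convergence is uniform away from $y=0$. Moreover, every sequence $\theta\to0$ has a subsequence along which $F^\theta(x)$ converges, locally uniformly in $x$, to a steady flow with $\theta=0$ joining $M_-$ to $N_{2u_*-u_-}$. This flow is a shock profile of the monatomic ellipsoidal model multiplied by a fixed function of $I$.
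\end{enumerate}
\end{theorem}

The number $\theta_0$ comes from a compactness argument and is not explicit. We do not prove uniqueness, and we do not exclude supersonic evaporation for a monatomic gas or for $\theta$ of order one.

We now discuss earlier work. The half-space problem and the numerical results of Sone, Aoki and their collaborators are surveyed in \cite{BGS}; polyatomic computations are in \cite{Fr}. Arthur and Cercignani \cite{AC} identified the sonic limit for a linearized BGK model. The nonlinear theory of \cite{UYY,LY2,BG,JLWY} requires inflow data close to the far field, which fails for sonic evaporation from a wall at rest. At large amplitude, Arkeryd and Nouri \cite{AN2} solved a Milne problem for a truncated collision kernel. Necessary conditions were derived from entropy in \cite{BGH,STG}, and for polyatomic gases in \cite{BBW,BW}. They leave a range of supersonic states open. Lemma \ref{frozen} below uses an inequality of the type introduced in \cite{BGH}.

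Weak shock profiles of the Boltzmann equation were constructed in \cite{CN,LY1}. Dispersed and partly dispersed shocks go back to \cite{BT,ZR}, and were classified within extended thermodynamics in \cite{TARS}. For the present model, Kosuge and Aoki \cite{KA} computed them and derived the slowly varying solution formally. Theorem \ref{shock} justifies that description at every Mach number.

Large-data slab problems were studied by Ukai \cite{Ukai} for the BGK model, and by Arkeryd and Nouri \cite{AN} for the Boltzmann equation. We take from \cite{AN} the idea of controlling slow particles by the entropy dissipation. Our dissipation estimate is a form of that of Park and Yun \cite{PY}.

We use the following notation.
\begin{itemize}
\item $\av{\cdot}_\pm$ is the integral over $\pm v_1>0$. Positive constants $c,C$ may change from line to line.
\item $m=G[1,0,1,1,1]$, $M_F=G[\rho,u,T,T,T]$ and $N_F=G[\rho,u,T_{tr},T_{tr},T_3]$.
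\item $h(a|b)=a\log(a/b)-a+b$, $H(F)=\av{F\log F}$, $H(F|N)=\av{h(F|N)}$ and $\Psi(F|N)=\av{v_1h(F|N)}$.
\item Convergence of distribution functions at a given $x$ is in $L^1_{v,I}$.
\end{itemize}

Section 2 collects identities for fluxes and entropy. Section 3 proves the uniform estimates, and Section 4 constructs steady flows. Section 5 studies the limit $\theta\to0$. The two theorems are proved in Sections 6 and 7.

\section{Fluxes and entropy dissipation}

\subsection{Moment identities}
By \eqref{mild}, a steady flow is an average of Gaussians whose parameters lie in a compact set. Hence
\begin{equation}\label{gauss}
ce^{-CE}\le F\le Ce^{-cE},\qquad |F(x)-F(x')|\le Ce^{-cE}\min\{1,|x-x'|/|v_1|\},
\end{equation}
with constants depending only on that set. This justifies all differentiations below.

The fluxes $j,P,Q$ are constant. Put $q=\av{v_1E_IF}$, $Q_{tr}=Q-q$, $W=\frac12\av{v_1^2|v|^2F}$ and $V=\av{v_1^2E_IF}$. Since $\T_3=T_3+\frac{3\theta}{n}(T_{tr}-T_3)$, we have
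\begin{equation}\label{mom}
q'=\frac{3\delta\theta}{2n}\rho(T_{tr}-T_3),\qquad
W'=j\Big(\frac{u^2}2+\frac32\T_1+\T_2\Big)-Q_{tr},\qquad
V'=\frac\delta2j\T_3-q .
\end{equation}
Formula \eqref{mild} also gives an averaging principle.
\begin{itemize}
\item[(A)] For $i=2,3$, $T_i(x)$ is an average, with positive weights, of the inflow temperatures and the values $\T_i(y)$, $y\in J$.
\end{itemize}

\subsection{Entropy}
Let $S=\av{v_1F\log F}$ and $D=\av{(F-\M)\log F}$, so that $S'=-D$.

\begin{lemma}\label{diss}
With $c_\nu=\min\{1-\nu,1+2\nu\}$, we have
\[
D\ge c_\nu H(F|N_F)+\theta H(N_F|M_F).
\]
Each $\T_i$ is a fixed convex combination of $T_1,T_2,T_3$, in which $T_1$ has weight at least $\theta/n$. Both $\T_1$ and $\T_2$ are comparable to $T_{tr}+\theta T_3$, uniformly in $\theta$.
\end{lemma}
\begin{proof}
Let $t'=(T_1,T_2,T_3)$ if $\nu\ge0$, and $t'=(T_2,\frac{T_1+T_2}2,T_3)$ if $\nu<0$. Then
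\[
(\T_1,\T_2,\T_3)=\theta(T,T,T)+(1-\theta)\{c_\nu(T_{tr},T_{tr},T_3)+(1-c_\nu)t'\},
\]
which gives the statements on $\T_i$.

The function $t\mapsto H(G[\rho,u,t])=C(\rho)-\frac\rho2\log(t_1t_2^2t_3^\delta)$ is convex. Its value at $t'$ is at most its value at $(T_1,T_2,T_3)$, which is at most $H(F)$. Therefore
\[
D\ge H(F)-H(\M)\ge\theta H(F|M_F)+(1-\theta)c_\nu H(F|N_F).
\]
Finally, $H(F|M_F)=H(F|N_F)+H(N_F|M_F)$ and $c_\nu\le1$.
\end{proof}

Let $N$ be a Maxwellian, or a two-temperature Maxwellian if $\theta=0$. Then $\Psi(F|N)-S$ is constant, so $\Psi(F|N)$ is non-increasing in $x$. At finite ends this gives
\begin{equation}\label{bdry}
-\av{|v_1|h(M_r|N)}_-\le\Psi(F(x)|N)\le\av{v_1h(M_l|N)}_+ .
\end{equation}
In particular, $\Psi(F|M_l)\le0\le\Psi(F|M_r)$.

At a finite end, let $j_{out},Q_{out}$ be the outgoing mass and energy fluxes, and let $P_{in}$ be the part of $P$ carried by the inflow. By the Cauchy--Schwarz inequality,
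\begin{equation}\label{CS}
P_{in}\le P\le P_{in}+\sqrt{2j_{out}Q_{out}} .
\end{equation}
In a slab, the outgoing mass and energy fluxes are bounded by the total incoming ones. At an infinite end, the fluxes and $\Psi$ are those of the far field. So if the end data lie in a compact set of Maxwellians, then
\begin{equation}\label{basic}
|j|+|Q|+\sup_J|\Psi(F|m)|+\int_JD\,dx\le C,\qquad c\le P\le C,
\end{equation}
with constants independent of $J$ and $\theta$.

\subsection{States with given fluxes}
Let $\sq(u)$ and $\sS(u)$ be the values of $q$ and $S$ for the state $N_u$ in \eqref{ray}. We have $\sq=\frac\delta2jt_I$, and $\sS=-j\log(u\,t_{tr}^{3/2}t_I^{\delta/2})$ up to a constant. Hence
\begin{equation}\label{qs}
\sq(u)=q_*+2j(u-u_*)^2,\qquad \sS'(u)=4j(u-u_*)\Big(\frac1{t_{tr}}-\frac1{t_I}\Big),
\end{equation}
where $q_*$ depends only on $j,P,Q$. By \eqref{roots}, $\sS'$ has the sign of $(u-u_*)(u-u_+)(u-u_-)$. Also $u_++u_-=\frac{n+2}{n+1}\omega<2u_*$.

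The physical entropy increases across a compressive shock in an ideal gas \cite{ZR}. Applied with the exponents $\gamma$ and $5/3$, this gives, for admissible values,
\begin{equation}\label{gap}
\sS(u_+)<\sS(u_-)\ \text{ if }u_+<u_-,\qquad \sS(2u_*-u)<\sS(u)\ \text{ if }u>u_* .
\end{equation}
In particular, $u$ is determined by the pair $(\sq(u),\sS(u))$.

\section{Estimates on the macroscopic fields}

\begin{proposition}\label{apriori}
Let $0<\theta\le1$ and $\varepsilon>0$. Let $F$ be a steady flow whose end data lie in a compact set $\mathcal K$ of Maxwellians. Assume that
\[
\text{\rm(a)}\ \ j\ge\varepsilon\text{ and }Q\ge\varepsilon,\qquad\text{or}\qquad\text{\rm(b)}\ \ J=[0,L]\text{ with }L\le1/\varepsilon.
\]
Then $c\le\rho,\T_1,\T_2,\T_3\le C$ and $|u|\le C$ on $J$. The constants depend only on $\mathcal K,\varepsilon,\nu,\delta$.
\end{proposition}

\begin{proof}
Put $\tau^2=u^2+\T_1$ and $\tau_0^2=u^2+T_{tr}$, so that $\tau_0\le C\tau$. Let $f(x,w)$ and $g(x,w)$ be the marginals of $F$ and $\M$ in $w=v_1$.

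\medskip\noindent{\bf Step I: $\rho\ge c$ and $|u|+T_1+T_2+T_3\le C$.}
In case (a), $\rho\ge j^2/P$. In case (b), $F\ge e^{-L/v_1}M_l$ for $v_1>0$. Hence $\rho\ge c$ and $u^2+T_1=P/\rho\le C$.

Let $T^*=\sup_J\max\{T_2,T_3\}$, which is finite. Suppose that $T^*$ exceeds $\sup T_1$ and the inflow temperatures. Then $\sup\T_i<T^*$ by Lemma \ref{diss}, and (A) gives $T^*<T^*$. So $T^*\le C$.

\medskip\noindent{\bf Step II: $\av{v_1^2(1+E)^2F}\le C$.}
Let $[a,b]\subset J$ with $b-a\le1$. Bound $P$ from below by \eqref{mild}, at $b$ for $w>1$ and at $a$ for $w<-1$. This gives
\[
\int_a^b\int_{|w|>1}g\,dw\,dy\le2eP .
\]
Let $R=1+\sup(|u|+\T_1)\le C$. For $|w|\ge R$, $\log g$ decreases in $|w|$ at rate at least one. Thus
\[
g(y,w)\le Ce^{-|w|}\int_{|w'|>1}g(y,w')\,dw'\qquad(|w|\ge R+1).
\]
Summing over unit intervals in \eqref{mild}, we get $f\le Ce^{-|w|}$ for $|w|\ge R+1$. Together with $\int w^2f\,dw=P$, this bounds $\int w^2(1+w^4)f\,dw$. By \eqref{mild} and Step I, the integral of $(1+E)^2F$ over $(v_2,v_3,I)$ is at most $C(1+w^4)f$.

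\medskip\noindent{\bf Step III: the pressure.} We claim that
\begin{equation}\label{press}
\rho\le CD\ \text{ if }\rho\tau_0^2\ge3P,\qquad\text{and always}\qquad\rho\tau^2\le C(1+D).
\end{equation}
If $\rho\tau_0^2\ge3P=3\rho(u^2+T_1)$, then $T_1\le T_{tr}/3$. So
\[
H(F|N_F)\ge H(G[\rho,u,T_1,T_2,T_3]\,|\,N_F)\ge c\rho .
\]
This proves the first assertion and, with Step I, the bound $\rho\tau_0^2\le C(1+D)$. It remains to bound $\theta\rho T_3$ when $T_3\ge2T_{tr}$. In that case $H(N_F|M_F)\ge c\rho$, so $\theta\rho\le CD$.

\medskip\noindent{\bf Step IV: no long interval is cold.} In case (a), we claim that there is $X\le C$ such that
\begin{equation}\label{warm}
\int_{x-X}^x\tau^2\,dy\ge1\qquad\text{whenever }[x-X,x]\subset J .
\end{equation}
By Step II, $0\le W,V\le C$. Let $\theta_1>0$ be fixed below. If $\theta\ge\theta_1$, then \eqref{mom} gives $(W+V)'\le C\tau^2/\theta_1-\varepsilon$, and \eqref{warm} follows.

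Now let $\theta<\theta_1$. By \eqref{mom} and \eqref{press},
\begin{equation}\label{WQ}
c\tau^2-Q_{tr}\le W'\le C\tau^2-Q_{tr},\qquad Q_{tr}'\ge-C\theta(1+D).
\end{equation}
Let $w_0>0$ be a lower bound for $\frac12\av{v_1^2|v|^2M}_+$ over $M\in\mathcal K$. Take $\ell$ large and put $\eta=w_0/(4\ell)$. Choose $\theta_1$ so small that $Q_{tr}$ drops by at most $\eta$ over any distance up to $2\ell$. The constants in the next two paragraphs do not depend on $\ell$. By \eqref{WQ}, it suffices to show that $Q_{tr}(b)>\eta$ whenever $B=[b-\ell,b]\subset J$.

Suppose that $Q_{tr}(b)\le\eta$. Then $Q_{tr}\le2\eta$ on $B$, and \eqref{WQ} gives $\int_B\tau^2\le C$. Also $q\ge\varepsilon/2$ on $B$, so the equation for $V$ gives $\int_B\T_3\ge c\ell$. As $\T_3\le T_3+C\tau^2$, we get $\int_BT_3\ge c\ell$. Since $T_3\le C$, there is a subset of $B$ of measure at least $c\ell$ on which $T_3\ge c$ and $\tau^2\le C/\ell$. On it, $\rho=P/(u^2+T_1)\ge c\ell$. Hence
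\[
\int_B\rho T_3\ge c\ell^2,\qquad\text{while}\qquad\int_B\rho T_{tr}\le C\ell
\]
by \eqref{press}. For large $\ell$, \eqref{mom} now gives $Q_{tr}(b-\ell)\le Q_{tr}(b)\le\eta$, and we can repeat the argument. If $J=\R$, this contradicts $Q_{tr}(-\infty)\ge c$.

Otherwise we reach some $b\in[\ell,2\ell)$, so that $Q_{tr}\le2\eta$ on $[0,\ell]$. By \eqref{WQ}, $W\ge w_0/2$ on $[0,\ell]$ and $\int_0^\ell\tau^2\le C$. On the other hand,
\[
W+\tfrac12\av{v_1^3|v|^2F}'=\tfrac12\av{v_1^2|v|^2\M}\le C\rho\tau^4\le C(\tau^2+D).
\]
Integrating and using Step II, we get $w_0\ell/2\le C$. This is false for large $\ell$, and \eqref{warm} is proved.

\medskip\noindent{\bf Step V: cold points dissipate.} There is $\kappa\ge c$ such that
\begin{equation}\label{fast}
\av{v_11_{v_1\ge\kappa}F}\ge c\qquad\text{on }J .
\end{equation}
In case (b), and within distance $X$ of a finite left end, the inflow term of \eqref{mild} gives this. Elsewhere, \eqref{warm} and Step I show that $\tau^2\ge1/(2X)$ on a subset of $[x-X,x]$ of measure at least $c$. Since $u>0$, on this subset $\int_\kappa^\infty g\,dw\ge c$ with $\kappa=1/(2\sqrt X)$. Then \eqref{mild} gives \eqref{fast}.

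We deduce that $D\ge c\tau_0^{-2}$ wherever $\tau_0$ is small. If $\rho\tau_0^2\ge3P$, this follows from \eqref{press}. Otherwise apply Young's inequality
\[
F\psi\le h(F|N_F)+N_F(e^\psi-1),\qquad \psi=\frac{\kappa v_1}{16\tau_0^2}1_{v_1\ge\kappa}.
\]
On its support, $\psi\ge\kappa^2/(16\tau_0^2)$ and $2\psi\le\frac{(v_1-u)^2}{4T_{tr}}+\frac14$. Therefore
\[
H(F|N_F)\ge c\tau_0^{-2}-C\rho e^{-c/\tau_0^2}\ge\tau_0^{-2}\big(c-Ce^{-c/\tau_0^2}\big).
\]
Let $B_\sigma=\{x\in J:\tau<\sigma\}$. By \eqref{basic}, for all small $\sigma$,
\begin{equation}\label{cold}
\int_{B_\sigma}\tau^{-2}\,dx\le C,\qquad |B_\sigma|\le C\sigma^2 .
\end{equation}

\medskip\noindent{\bf Step VI: $\rho\le C$.}
Let $\rho^*=\sup\rho<\infty$ and $0<a\le\sigma/4$. By \eqref{mild},
\[
\rho(x)\le\frac P{a^2}+C+\int_J\int_{|w|<a}K(x-y,w)g(y,w)\,dw\,dy .
\]
For $|w|\le\tau/4$ we have $g\le C\rho/\tau$, because either $\T_1\ge\tau^2/2$ or $|w-u|\ge\tau/4$. Since $\int K(z,w)\,dz=1$, the points $y\notin B_\sigma$ contribute at most $C\rho^*a/\sigma$.

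For $y\in B_\sigma$, use $K(z,w)\le|w|^{-3/4}|z|^{-1/4}$ and $\int|w|^{-3/4}g\,dw\le C\rho\tau^{-3/4}$. By H\"older's inequality and \eqref{cold}, these points contribute at most
\[
C\rho^*\Big(\int_{B_\sigma}\tau^{-2}dy\Big)^{3/8}\Big(\int_{B_\sigma}|x-y|^{-2/5}dy\Big)^{5/8}\le C\rho^*|B_\sigma|^{3/8}\le C\rho^*\sigma^{3/4}.
\]
Choosing first $\sigma$ and then $a$ small, we obtain $\rho^*\le C+\rho^*/2$.

\medskip\noindent{\bf Step VII: $T_{tr},T_3\ge c$.}
In case (b), the inflow term gives $\rho T_2,\rho T_3\ge c$. In case (a), we have $u=j/\rho\ge c$. Let $t=\inf_J\min\{T_{tr},T_3\}>0$, and suppose that $t$ is small. By (A) and the formula for $\T_3$, $\inf T_3$ is at least the minimum of $\inf T_{tr}$ and the inflow temperatures. So $T_{tr}(x)\le2t$ at some point $x$. Moreover, $F\le Ct^{-n/2}$ everywhere by \eqref{mild}.

At this point $x$, $\av{|v_1|F}_-\le\rho T_1/u\le Ct$. Hence $\av{|v_1|F\log^+F}_-\le C$, and Steps II and VI give $\av{|v_1|h(F|m)}_-\le C$. By \eqref{basic}, $\av{v_1h(F|m)}_+\le C$.

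By Chebyshev's inequality, half of the mass of $F(x)$ lies in the set
\[
\{|v-(u,0,0)|^2\le24t,\ E_I\le C\}.
\]
This set has measure at most $Ct^{3/2}$, and $v_1\ge c$ on it. Jensen's inequality gives $\av{v_1h(F|m)}_+\ge c\log(1/t)-C$. Thus $t\ge c$, and Lemma \ref{diss} completes the proof.
\end{proof}

\section{Existence of steady flows}

\subsection{Compactness and the slab problem}

\begin{lemma}\label{compact}
Let $F_k$ be steady flows on $J_k$ with parameters $0<\theta_k\to\theta\in[0,1]$. Assume that they satisfy case {\rm(a)} of Proposition \ref{apriori} with the same $\mathcal K$ and $\varepsilon$. Assume also that either $x_k=0$ and $J_k\to[0,\infty)$, or $J_k-x_k\to\R$. Then a subsequence of $F_k(x_k+\cdot)$ converges, locally uniformly in $x$, to a steady flow with parameter $\theta$. Its moments, $S$ and $D$ converge as well.
\end{lemma}
\begin{proof}
The bounds \eqref{gauss} are uniform, so the fields are equicontinuous. The Arzel\`a--Ascoli theorem and dominated convergence in \eqref{mild} give a mild solution $F$ satisfying the same bounds.

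Its dissipation $D$ is integrable and uniformly continuous, so it tends to zero at an infinite end. Apply Lemma \ref{diss} and Pinsker's inequality. If $\theta>0$, every limit point of $F(x)$ is a Maxwellian with fluxes $j,P,Q$. If $\theta=0$, then $q$ is constant, and every limit point is a state $N_u$ with $\sq(u)=q$. In either case there are at most two candidates. The set of limit points is connected, so $F(x)$ converges.
\end{proof}

We solve slab problems in which the right inflow is adjusted to the solution. Let $\Pi_Z$ be the nearest-point projection onto a compact box $Z\subset\R^d$.

\begin{lemma}\label{slab}
Fix $\theta>0$, $L$, $M_l$ and a continuous family of Maxwellians $M_z$, $z\in Z$. Let $\Gamma(z,F)\in Z$ be a continuous function of $z$, of the fluxes of $F(0)$ and of $\Psi(F(L/2)|M_l)$. Then there are $z\in Z$ and a steady flow $F$ on $[0,L]$, with inflows $M_l$ and $M_z$, such that $z=\Gamma(z,F)$.
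\end{lemma}
\begin{proof}
Let $Y=(\log\rho,u,\log\T_1,\log\T_2,\log\T_3)\in C([0,L];\R^5)$ describe a family of Gaussians $\M$. For $z\in\R^d$ and $s\in[0,1]$, solve the linear equation $v_1\partial_xF=s(\M-F)$ with inflows $M_l$ and $M_{\Pi_Zz}$. Let $Y_F$ describe $\M_{\nu,\theta}(F)$.

On bounded sets of $Y$, the bounds \eqref{gauss} hold uniformly. Hence
\[
(s,Y,z)\mapsto\big(Y_F,\Gamma(\Pi_Zz,F)\big)
\]
is continuous and compact. For $s=0$ its range is bounded. For $s>0$, a fixed point is, after rescaling $x$, a steady flow on $[0,sL]$. These are bounded by case (b) of Proposition \ref{apriori}. The Leray--Schauder degree on a large ball is therefore one, and there is a fixed point for $s=1$.
\end{proof}

\subsection{Evaporation layers}
The map $F\mapsto aF(\lambda x,\lambda v,\lambda^\delta I)$ preserves steady flows and Mach numbers. We may therefore take the inflow of an evaporation layer to be $m$. Then $P\ge1/2$.

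\begin{proposition}\label{exevap}
Let $0<\theta\le1$ and $0<\mu\le1$. There is an evaporation layer whose far field either has Mach number $\mu$ or is supersonic.
\end{proposition}
\begin{proof}
Let $R=2\max\{j,0\}\max\{Q,0\}/P^2$. For a Maxwellian with $u>0$,
\[
R=\mathcal R(\Ma)=\frac{\gamma\Ma^2(\gamma\Ma^2+n+2)}{(\gamma\Ma^2+1)^2}.
\]
The function $\mathcal R$ increases on $(0,1]$ and decreases on $[1,\infty)$. Put $r=\mathcal R(\mu)$, $j_w=\av{v_1m}_+$ and $Q_w=\av{v_1Em}_+$. For
\[
z=(\bar j,\bar Q,\bar\mu)\in Z=[\varepsilon,j_w]\times[\varepsilon,Q_w]\times[\mu_0,1],
\]
let $M_z$ be the Maxwellian with mass flux $\bar j$, energy flux $\bar Q$ and Mach number $\bar\mu$. Apply Lemma \ref{slab} with $M_l=m$ and $\Gamma=\Pi_Z(j,Q,\bar\mu+r-R)$. Since $j\le j_w$ and $Q\le Q_w$, we have $\bar j=\max\{j,\varepsilon\}$ and $\bar Q=\max\{Q,\varepsilon\}$. In the next two paragraphs, the constants do not depend on $\varepsilon$, $\mu_0$ or $L$.

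Suppose that $\min\{j,Q\}\le\varepsilon$, with $\varepsilon$ small. Then $R\le C\varepsilon<r$, so $\bar\mu=1$. By scaling, the sonic inflow $M_z$ carries mass flux $C\bar j$, energy flux $C\bar Q$ and $P_{in}=C(\bar j\bar Q)^{1/2}$. So \eqref{CS} at $x=L$ gives $\frac12\le P\le C(\bar j\bar Q)^{1/2}\le C\sqrt\varepsilon$, which is false. Hence $\bar j=j>\varepsilon$ and $\bar Q=Q>\varepsilon$.

Suppose that $R>r$. Then $\bar\mu=\mu_0$, and $P\ge\av{v_1^2M_z}_-\ge c\sqrt{jQ}/\mu_0$. So $R\le C\mu_0^2$, which is false for small $\mu_0$. Thus either $R=r$, or $R<r$ and $\bar\mu=1$.

Let $L\to\infty$. Lemma \ref{compact} gives an evaporation layer with some far field $M$. If $R=r$ in the limit, we are done. Otherwise $M_z$ tends to a sonic Maxwellian $\bar M$ with the same $j$ and $Q$ as $M$, and $\Psi(M|\bar M)\ge0$ by \eqref{bdry}.

Parametrize the Maxwellians $M$ with these $j$ and $Q$ by their velocity $u$. Then $u^2+(n+2)T$ is fixed, and
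\[
\Psi(M|\bar M)=S-\bar S-\frac{\bar u}{\bar T}(P-\bar P),\qquad
\frac{d}{du}\Psi(M|\bar M)=\frac ju(1-\Ma^2)\Big(\frac{\bar uT}{u\bar T}-1\Big),
\]
where bars refer to $\bar M$. The derivative is positive for $u<\bar u$, so $\Psi(M|\bar M)<0$ for subsonic $M$. Our far field is therefore not subsonic. It is not sonic either, because $R<r\le\mathcal R(1)$.
\end{proof}

\subsection{Shock profiles}

\begin{proposition}\label{exshock}
For $0<\theta\le1$ and every Maxwellian $M_-$ with $\Ma>1$, there is a shock profile.
\end{proposition}
\begin{proof}
Fix a small $\eta>0$. Apply Lemma \ref{slab} with $M_l=M_-$, $M_z=zM_-$, $Z=[1,z_1]$ and
\[
\Gamma=\Pi_Z\big(z+\eta+\Psi(F(L/2)|M_-)\big).
\]
If $z=1$, then \eqref{bdry} gives $\Psi(F|M_-)\equiv0$, which is incompatible with $z=\Gamma$. So $z>1$, and $\Psi(F(L/2)|M_-)\ge-\eta$. By monotonicity, $\av{|v_1|h(F(0)|M_-)}_-\le\eta$.

For $\psi\in\{1,v_1,E\}$, Young's inequality gives
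\[
\pm\sqrt\eta\,\psi(F-M_-)\le h(F|M_-)+M_-\big(e^{\pm\sqrt\eta\psi}-1\mp\sqrt\eta\,\psi\big).
\]
Integrate this against $|v_1|1_{v_1<0}$ at $x=0$. We find that the fluxes are within $C\sqrt\eta$ of those of $M_-$, with $C$ independent of $z_1$ and $L$. Since $P\ge z\av{v_1^2M_-}_-$, we have $z<z_1$ if $z_1$ is large. Hence $\Psi(F(L/2)|M_-)=-\eta$.

Translate by $L/2$ and let $L\to\infty$. Lemma \ref{compact} gives a steady flow on $\R$. Its far field $M$ at $-\infty$ satisfies $-\eta\le\Psi(M|M_-)\le0$. By its fluxes, $M$ is close to $M_-$ or to $M_+$. The second case is excluded for small $\eta$, since $\Psi(M_+|M_-)<0$ by \eqref{gap}.

Among Maxwellians, $\Psi(\cdot|M_-)$ has a strict local minimum at $M_-$. Indeed, its second variation is $\av{v_1\psi^2M_-}$ on the span of $1,v_1,E$. The eigenvalues of this form relative to $\av{\psi^2M_-}$ are the characteristic speeds $u_-$ and $u_-\pm\sqrt{\gamma T_-}$, which are positive. So $M=M_-$. The far field at $+\infty$ has the same fluxes and $\Psi\le-\eta$, so it is $M_+$.
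\end{proof}

\section{The limit of slow relaxation}

\begin{lemma}\label{slow}
Let $0<\theta_k\to0$. Let $F_k$ be steady flows on $J=[0,\infty)$ or $J=\R$ that satisfy case {\rm(a)} of Proposition \ref{apriori} with the same $\mathcal K$ and $\varepsilon$. Along a subsequence the fluxes converge; let $N_u,u_*,u_\pm,\sq,\sS$ refer to their limits. There is a function $U$ on the interior of $J$, with one-sided limits and with values in a compact set of admissible velocities, such that the following hold along a further subsequence.
\begin{enumerate}
\item $F_k(y_k/\theta_k)\to N_{U(y)}$ whenever $y_k\to y$ and $U$ is continuous at $y$.
\item $\sS(U)$ is non-increasing. Every jump of $U$ goes from some $u>u_*$ to $2u_*-u$.
\item The function $\zeta=(U-u_*)^2$ is Lipschitz, and
\begin{equation}\label{zeta}
\zeta'=-2k_\delta(U-u_+)(U-u_-)/U\qquad\text{a.e.}
\end{equation}
\item Suppose that $U(+\infty)=\bar u$ and $S_k(+\infty)\to\sS(\bar u)$. Then $F_k(x_k)\to N_{\bar u}$ whenever $\theta_kx_k\to+\infty$. The same holds at $-\infty$.
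\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{mom}, the functions $q_k(y/\theta_k)$ are uniformly Lipschitz. The functions $S_k(y/\theta_k)$ are monotone and uniformly bounded. By the theorems of Arzel\`a--Ascoli and Helly, we may assume that they converge to $\hat q$ and $\hat S$.

Let $\hat S$ be continuous at $y$, and let $y_k\to y$. Any limit of $F_k(y_k/\theta_k+\cdot)$ given by Lemma \ref{compact} has $S\equiv\hat S(y)$, and hence $D\equiv0$. By Lemma \ref{diss}, it equals a state $N_u$ with $(\sq(u),\sS(u))=(\hat q(y),\hat S(y))$. This determines $u=:U(y)$.

The map $u\mapsto(\sq,\sS)$ is injective and continuous on the compact set of values that occur. So $U$ has one-sided limits, and it jumps exactly where $\hat S$ does. This proves (1). At a jump, $\sq$ is unchanged and $\sS$ decreases, so (2) follows from \eqref{qs} and \eqref{gap}. Passing to the limit in the integrated equation for $q$ gives
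\[
\hat q'=\frac{3\delta}{2n}\,\frac jU\,\big(t_{tr}(U)-t_I(U)\big).
\]
By \eqref{roots} and \eqref{qs}, this is \eqref{zeta}.

For (4), let $\theta_kx_k\to+\infty$. By monotonicity, $S_k(x_k+\cdot)\to\sS(\bar u)$. As above, every limit point of $F_k(x_k)$ then lies in the finite set $\{N_u:\sS(u)=\sS(\bar u)\}$. Choose $Y_k\to\infty$ so slowly that $Y_k\le\theta_kx_k$ and $F_k(Y_k/\theta_k)\to N_{\bar u}$. Suppose that $F_k(x_k)$ had another limit point. By continuity in $x$, we could find $x_k'\in[Y_k/\theta_k,x_k]$ with $F_k(x_k')$ at a small fixed distance from $N_{\bar u}$. This contradicts the first observation, applied to $x_k'$.
\end{proof}

We will use the following consequence of (2). On an interval where $\zeta>0$, the sign of $U-u_*$ changes at most once, and only from positive to negative. Apart from this jump, $U$ is a smooth solution of \eqref{ode} there.

\section{Proof of Theorem \ref{evap}}

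\subsection{The frozen Knudsen layer}

\begin{lemma}\label{frozen}
Let $\theta=0$. Let $F$ be a steady flow on $[0,\infty)$ with inflow $m$ and far field $N=G[\rho,u,t,t,t_I]$, where $u>0$. Then:
\begin{enumerate}
\item $t_I=1$;
\item if $u\ge1$, then $t\ne1$;
\item if $\delta\ge2$ and the roots in \eqref{roots} are real, then $u<u_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Here $\T_3=T_3$. By (A), $T_3$ attains neither a maximum above $1$ nor a minimum below $1$. So it lies between $1$ and $t_I$. The flux $\av{v_1(\frac2\delta E_I-1)F}$ is constant and equals $j(t_I-1)$. At $x=0$ only velocities $v_1<0$ contribute to it, and by \eqref{mild} their contribution is zero or has the sign of $1-t_I$. Hence $t_I=1$.

For (2) and (3), apply \eqref{bdry} with the two-temperature Maxwellian
\[
N'=m\exp\big(\tfrac45v_1-\tfrac14|v|^2\big).
\]
Using $t_I=1$, $\av{v_1^2m}_+=\frac12$ and $\av{v_1|v|^2m}_+=4\av{v_1m}_+$, we compute
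\[
\Psi(N|N')=j\log(j/\F)-j+\av{v_1N'},\qquad \av{v_1h(m|N')}_+=-\tfrac25+\av{v_1N'}_+,
\]
where
\[
\F=\F(u,t)=u\,t^{3/2}\exp\Big(\frac32+\frac45\Big(u+\frac tu\Big)-\frac34(u^2+5t)\Big).
\]
Since $j\log(j/\F)-j\ge-\F$, it follows that $\F\ge\frac25-\av{|v_1|N'}_-$. Now
\[
\av{|v_1|N'}_-=\frac4{9\sqrt{2\pi}}\int_0^\infty se^{-zs-s^2/2}\,ds,\qquad z=\frac45\sqrt{\frac23}>0.65 .
\]
The integral decreases in $z$ and equals $1-ze^{z^2/2}\int_z^\infty e^{-s^2/2}ds$. At $z=0.65$ its value is $0.4810\ldots$. So $\av{|v_1|N'}_-<0.086$, and
\begin{equation}\label{num}
\F(u,t)>0.314 .
\end{equation}
We note that
\[
\partial_u\log\F=\frac1u+\frac45\Big(1-\frac t{u^2}\Big)-\frac32u
\]
is negative for $u\ge1.25$, and also for $t=1$, $u\ge1$. Since $\F(1,1)=e^{-1.4}<0.25$, assertion (2) follows.

(3) Suppose that $u\ge u_*$, that is, $t\le\frac35u^2$. We have $\omega=u+t/u$ and $2Q/j=u^2+5t+\delta$. The roots are real, so
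\begin{equation}\label{real}
u^2+5t+\delta\le\frac{(\delta+5)^2}{4(\delta+4)}\,\omega^2\le\Big(\frac{49}{24}+\frac{\delta-2}4\Big)\omega^2 .
\end{equation}

\noindent{\bf Claim:} $u\ge1.25$, and $u\ge1.43$ if $0.2\le t\le0.73$.

First let $\omega\ge2$. Then $u\ge\frac58\omega\ge1.25$. If also $t\le0.73$ and $u\le1.43$, then $\omega\le1.43+0.73/1.43<2$, a contradiction.

Next let $\omega<2$. Then \eqref{real} gives $u^2+5t+2\le\frac{49}{24}\omega^2$, that is,
\[
25u^2-22t+49t^2/u^2\ge48 .
\]
For $t\le\frac35u^2$, the left side is at most $29.44\,u^2$, so $u\ge1.25$. In this range it is also increasing in $u$. At $u=1.43$ it is convex in $t$, and it is less than $47.9$ at both $t=0.2$ and $t=0.73$. This proves the claim.

For fixed $u$, $\F$ increases up to $t=\frac32\big(\frac{15}4-\frac4{5u}\big)^{-1}$ and then decreases. This point is $0.470\ldots$ for $u=1.43$ and $0.482\ldots$ for $u=1.25$. By the claim and the monotonicity in $u$, $\F(u,t)$ is at most the largest of
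\[
\max_t\F(1.43,t)=0.312\ldots,\qquad \F(1.25,0.2)=0.226\ldots,\qquad \F(1.25,0.73)=0.303\ldots .
\]
This contradicts \eqref{num}.
\end{proof}

\subsection{Exclusion of supersonic layers}
By Proposition \ref{exevap}, it is enough to show that there is no supersonic evaporation layer for small $\theta$. Suppose instead that $0<\theta_k\to0$, and that $F_k$ are evaporation layers with inflow $m$ and supersonic far fields $M_k$.

\medskip\noindent{\bf Step I: compactness.}
Let $\rho,u,T$ be the parameters of $M_k$. The inequality $\Psi(M_k|m)\le0$ reads
\[
\log\rho-\frac n2\log T-\frac{n+2}2+\frac{u^2+(n+2)T}2\le0 .
\]
Thus $\rho\le CT^{n/2}e^{-(u^2+T)/2}$. Since $\rho(u^2+T)=P\ge1/2$, the $M_k$ lie in a compact set. Since $u^2>\gamma T$, we have $j_k,Q_k\ge c$.

Pass to a subsequence as in Lemmas \ref{compact} and \ref{slow}. The roots for the limiting fluxes are real, and $M_k\to N_{u_-}$. Near the wall, $F_k$ converges to a steady flow with $\theta=0$ and some far field $N_{u_0}$. By Lemma \ref{frozen}, $u_0<u_*$ and $t_I(u_0)=1$.

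\medskip\noindent{\bf Step II: the relaxation zone.}
The functions $q_k(y/\theta_k)$ are uniformly Lipschitz up to $y=0$, and $S_k$ is monotone. Hence
\[
\sq(U(0+))=\sq(u_0),\qquad \sS(u_-)\le\sS(U(y))\le\sS(u_0)\quad(y>0).
\]
By \eqref{gap}, $U(0+)=u_0$.

Suppose that $u_0\ge u_-$. Since $\sS$ strictly decreases on $[u_-,u_*)$, we get $u_0=u_-$. Then $t_{tr}(u_0)=t_I(u_0)=1$ and $u_0^2\ge\gamma>1$, contrary to Lemma \ref{frozen}(2).

So $u_0<\min\{u_-,u_*\}$. The solution of \eqref{ode} starting at $u_0$ tends monotonically to $u_+<u_*$. It never has $\zeta=0$ and cannot jump, so it coincides with $U$. It follows that $\sS(u_+)\ge\sS(u_-)$, and \eqref{gap} forces $u_+=u_-$. We are left with the sonic case:
\begin{equation}\label{sonic}
U(y)<u_+=u_-<u_*,\qquad \sS(U(y))>\sS(u_+)\qquad\text{for all }y>0 .
\end{equation}

\medskip\noindent{\bf Step III: the sonic point cannot be crossed.}
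The limit equation does not distinguish a slightly supersonic far field from a sonic one, so we now work at fixed large $k$. Since $u_+\ne u_*$, the map $N\mapsto(j,P,Q,q)$ is a diffeomorphism near $N_{u_+}$ on two-temperature Maxwellians. By Lemma \ref{slow}(4), there is $Y$ such that $F_k(x)$ is as close to $N_{u_+}$ as we wish for $x\ge x_0:=Y/\theta_k$ and large $k$. We drop the index $k$. All constants below are independent of it.

Let $\hat N(q)$ be the two-temperature Maxwellian near $N_{u_+}$ with fluxes $j,P,Q,q$. The far field is $\hat N(q_\infty)$, where $q_\infty=q(+\infty)$. Let $\sigma(q)$ be the entropy flux of $\hat N(q)$ minus that of the far field, and put
\[
\Sigma(x)=S(x)-S(+\infty)=\int_x^\infty D\,dx' .
\]
By \eqref{qs}, $\sigma'=1/t_{tr}-1/t_I$. The far field is the larger of two distinct roots of \eqref{roots}, and it lies below $u_*$, where $\sq$ is decreasing. Hence $\sigma(q_\infty)=\sigma'(q_\infty)=0$ and $\sigma''(q_\infty)<0$. By Taylor's formula,
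\begin{equation}\label{cubic}
\sigma(q)\le C|q-q_\infty|^3,\qquad\text{and}\qquad\sigma(q)\le0\ \text{ for }|q-q_\infty|<r_k,
\end{equation}
for some $r_k>0$ that may depend on $k$.

Let $x\ge x_0$ and $\hat N=\hat N(q(x))$. We have $(\sqrt a-\sqrt b)^2\le h(a|b)$. So by \eqref{gauss} and Lemma \ref{diss}, the four fluxes of $N_F$ differ from those of $F$ by at most $C\sqrt D$. Therefore
\[
H(F|\hat N)=H(F|N_F)+H(N_F|\hat N)\le CD .
\]
Since $F$ and $\hat N$ have the same four fluxes, H\"older's inequality gives
\begin{equation}\label{loj}
\Sigma-\sigma(q)=\Psi(F|\hat N)\le H(F|\hat N)^{3/4}\av{v_1^4h(F|\hat N)}^{1/4}\le CD^{3/4}.
\end{equation}
Also $D\ge c\theta(T_{tr}-T_3)^2$ by Lemma \ref{diss}, so \eqref{mom} gives
\begin{equation}\label{speed}
|q'|\le C\sqrt{\theta D}.
\end{equation}

Consider the set of $x\ge x_0$ at which $\sigma(q(x))>\Sigma(x)/2$. It contains $x_0$ for large $k$. Indeed, $\sigma(q(x_0))$ and $\Sigma(x_0)$ both tend to $\sS(U(Y))-\sS(u_+)$, which is positive by \eqref{sonic}. By \eqref{cubic}, $|q-q_\infty|\ge r_k$ on this set, so the set is bounded. At its supremum $x_*$ we have
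\[
q(x_*)\ne q_\infty,\qquad \Sigma(x_*)=2\sigma(q(x_*))\le C|q(x_*)-q_\infty|^3 .
\]

We finish with a length estimate in the manner of \L{}ojasiewicz. For $x>x_*$, \eqref{loj} gives $D\ge c\Sigma^{4/3}$. Hence $\sqrt D\le-C(\Sigma^{1/3})'$ where $\Sigma>0$, while $D=0$ where $\Sigma=0$. By \eqref{speed},
\[
|q(x_*)-q_\infty|\le C\sqrt\theta\int_{x_*}^\infty\sqrt D\,dx\le C\sqrt\theta\,\Sigma(x_*)^{1/3}\le C\sqrt\theta\,|q(x_*)-q_\infty| .
\]
This is impossible for small $\theta$. The proof of Theorem \ref{evap} is complete.\qed

\section{Proof of Theorem \ref{shock}}

Existence is Proposition \ref{exshock}. Fix a level $S_0\in(\sS(u_+),\sS(u_-))$. If $u_->u_*$, take $S_0>\sS(2u_*-u_-)$, which is possible by \eqref{gap}. Translate each profile so that $S(0)=S_0$. Given $\theta_k\to0$, Lemma \ref{slow} provides a limit $U$ on $\R$ with
\begin{equation}\label{norm}
\sS(U(0-))\ge S_0\ge\sS(U(0+)).
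\end{equation}
We identify $U$ using \eqref{zeta} and the fact that $\zeta$ is bounded and non-negative.

\medskip\noindent{\bf Step I: the range of $U$.}
Suppose that $U(y_0)>\max\{u_-,u_*\}$. As $y$ decreases from $y_0$, $U$ stays above $u_*$ and $\zeta$ grows at least linearly. This is impossible, so $U\le\max\{u_-,u_*\}$.

If $u_-\le u_*$, there are thus no jumps. If moreover $U(y_0)\in(u_-,u_*]$, then $\zeta$ decreases at least linearly for $y>y_0$, which is impossible. So $U\le u_-$ in every case.

If $u_->u_*$, then $\zeta$ has no zero, since \eqref{zeta} would give $\zeta'\ge c$ on both sides of it. If $U(y_0)\in(u_*,u_-)$, then $\zeta$ decreases at least linearly as $y$ decreases from $y_0$, which is impossible. So $u_-$ is the only value above $u_*$, and any jump lands at $2u_*-u_->u_+$.

Finally, suppose that $U(y_0)<u_+$. Then there is no jump before $y_0$, and $\zeta$ grows at least linearly as $y$ decreases. Hence $u_+\le U\le u_-$. By \eqref{norm}, $U$ is identically equal to neither $u_+$ nor $u_-$.

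\medskip\noindent{\bf Step II: the outer limit.}
On $u_+<U<\min\{u_-,u_*\}$, equation \eqref{ode} is regular and its solutions decrease to $u_+$.

If $u_-<u_*$, then $u_\pm$ are simple rest points, and $U$ is the orbit joining them.

If $u_-=u_*$, the equation reduces to $UU'=-k_\delta(U-u_+)$. Followed backward, $U$ reaches $u_-$ at a finite point with non-zero slope. Before that point $\zeta=0$, because $\zeta'\ge0$.

If $u_->u_*$, a solution in $(u_+,u_*)$ followed backward would reach $u_*$, or leave every compact admissible set, within a finite distance. So it must begin with a jump from $u_-$, and $U=u_-$ before the jump. By \eqref{norm} and the choice of $S_0$, the jump is at $y=0$.

In each case \eqref{norm} fixes the translation. So $U$ does not depend on the subsequence, and the whole family converges. The stated uniformity follows from parts (1) and (4) of Lemma \ref{slow}.

\medskip\noindent{\bf Step III: the inner limit.}
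Let $u_->u_*$. By Lemma \ref{compact}, a subsequence of $F^{\theta_k}$ converges to a steady flow $F$ on $\R$ with $\theta=0$. It has $q\equiv\sq(u_-)$ and $S(0)=S_0$. Its far fields therefore belong to $\{N_{u_-},N_{2u_*-u_-}\}$. Since $S$ is non-increasing and $S_0$ lies strictly between their entropy fluxes, $F$ joins $M_-$ to $N_{2u_*-u_-}$.

Both far fields have internal temperature $T_-$, the temperature of $M_-$. By (A), $T_3$ cannot attain an extremum unless it is constant, so $T_3\equiv T_-$. Then \eqref{mild} shows that
\[
F=f(x,v)\,\Lambda_\delta T_-^{-\delta/2}e^{-E_I/T_-},
\]
where $f$ is a shock profile of the monatomic ellipsoidal model with parameter $\nu$.\qed

\end{document}
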